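\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\HS}{{\rm HS}}
\newcommand{\PP}{\mathcal P}
\newcommand{\F}{\mathbb F}

\begin{document}
\title{\bf The distance-regular graphs of large diameter\\ with half dual polar or alternating forms parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a distance-regular graph whose diameter exceeds a certain absolute constant. Suppose first that $\Gamma$ has the intersection array of a half dual polar graph. We show that $\Gamma$ is a half dual polar graph, an Ustimenko graph, or one of the twisted half dual polar graphs of Qiao, Xia, Ge and Koolen. Suppose next that $\Gamma$ has the intersection array of the alternating forms graph ${\rm Alt}_n(q)$ with $n$ even. We show that $\Gamma$ is an alternating forms graph, a quadratic forms graph, or a twisted alternating forms graph. For odd $n$ we reach the same conclusion under a bound on the local eigenvalues. We use the Norton algebra to attach a projective space to each vertex, and we assemble these spaces into a polar space.
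\end{abstract}

\section{Introduction}

Bannai and Ito \cite{BI} asked for a classification of the $Q$-polynomial distance-regular graphs of large diameter. One part of this program is to find all the graphs that share their intersection array with a classical graph \cite[Section~18.5]{DKT}. We recall some of the progress. In \cite{Eg1} the problem is solved for the Hamming graphs. In \cite{TJ} it is solved for the Johnson graphs. In \cite{Me1,Me2} it is solved for most Grassmann graphs and most bilinear forms graphs. In \cite{GK2} it is solved for the square bilinear forms over $\F_2$.

Two arrays have resisted, and each is shared by several graphs. In \cite{Eg2} it is shown that the quadratic forms graph ${\rm Qua}_{n-1}(q)$ has the array of the alternating forms graph ${\rm Alt}_n(q)$. In \cite{IMU} it is shown that the Ustimenko graph has the array of the half dual polar graph $D_{n,n}(q)$. In \cite{QXGK}, for even $q$, new graphs $\widetilde{\rm Alt}_n(q)$ and $\widetilde D_{n,n}(q)$ with these arrays are constructed; they are not vertex-transitive. The earlier characterizations known to us assume more than the array. In \cite{BC} a point-line geometry is given, and in \cite{MS,MPS} the local graph is given.

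In the present paper we show that for large diameter the above lists are complete, subject to one extra hypothesis for ${\rm Alt}_n(q)$ with $n$ odd. For integers $q\ge2$ and $j,n$, write $[j]=(q^j-1)/(q-1)$ and $n'=2\lceil n/2\rceil-1$. There is an absolute constant $n_0$ for which the following two theorems hold.

\begin{theorem}\label{A}
Let $q\ge2$ and $n\ge n_0$. Let $\Gamma$ be a distance-regular graph with classical parameters $(\lfloor n/2\rfloor,q^2,q^2+q,q[n'])$. Then $q$ is a prime power, and $\Gamma$ is $D_{n,n}(q)$, or the Ustimenko graph ($q$ odd), or $\widetilde D_{n,n}(q)$ ($q$ even).
\end{theorem}

\begin{theorem}\label{B}
Let $q\ge2$ and $n\ge n_0$. Let $\Gamma$ be a distance-regular graph with classical parameters $(\lfloor n/2\rfloor,q^2,q^2-1,q^{n'}-1)$. If $n$ is odd, assume that each local graph has second largest eigenvalue at most $q^{n-1}-q^2-1$. Then $q$ is a prime power, and $\Gamma$ is ${\rm Alt}_n(q)$, or ${\rm Qua}_{n-1}(q)$, or $\widetilde{\rm Alt}_n(q)$ ($q$ even).
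\end{theorem}

We have not been able to remove the hypothesis for odd $n$ in Theorem~\ref{B}. The constant $n_0$ is effective, but we do not compute it.

This work grew out of the paper of Terwilliger and Williford \cite{TW}. For the bilinear forms graph, they relate Norton multiplication by a vertex to the local eigenvalues, and they restate the balanced set condition \cite{T1} as a symmetry of Norton products. They ask how far such symmetries can classify graphs. For our arrays, Norton multiplication by a vertex is essentially a projection. The symmetry of the Norton product forces these projections to behave like commuting events in a probability space. The events give a projective space at each vertex, and its hyperplanes extend to convex subsets of $\Gamma$. These subsets become the points of a polar space. The last idea goes back to Cameron \cite{Cam}, and the subsets resemble the descendents of Tanaka \cite{Ta}. We also borrow the clique method of Bose and Laskar \cite{BL}, and the idea of adjoining points at infinity from Cohen and Shult \cite{CS}.

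Here is the plan. Section 2 lists the results that we quote. Section 3 describes the two arrays. In Section 4 we find the large cliques. In Section 5 we study the Norton algebra. In Section 6 we obtain the local projective spaces. In Sections 7 and 8 we construct the points and separate four cases. In Section 9 we obtain the polar space. In Section 10 we finish the proofs. Section 11 poses two problems.

\section{Preliminaries}

Let $\Gamma$ be a distance-regular graph with vertex set $X$, distance $\partial$, valency $\kappa$, and classical parameters $(D,b,\alpha,\beta)$, where $D\ge3$ and $b\ge2$. We use the following facts from \cite[Section~8.4]{BCN}. The eigenvalues are $\theta_i=b^{-i}b_i-(b^i-1)/(b-1)$, and this ordering is $Q$-polynomial. Let $V_i$ be the $\theta_i$-eigenspace, viewed as a space of functions on $X$, and put $m_1=\dim V_1$. The function $g_x(u)=b^{-\partial(x,u)}$ lies in $V_0+V_1$. The product of two functions in $V_0+V_1$ lies in $V_0+V_1+V_2$.

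For a vertex $x$, let $B$ be the adjacency matrix of the local graph $\Gamma(x)$ plus $I$. Eigenvalues of $B$ on the orthogonal complement of the all-ones vector $\mathbf 1$ are called \emph{nonprincipal}.

\begin{lemma}\label{terw}
{\rm (See \cite[Section~4]{GK1} and \cite[Theorem~4.4.3]{BCN}.)}
Let $\alpha>0$, and let $Bv=\mu v$ with $0\ne v\perp\mathbf 1$. Then $\mu\le\beta-\alpha$, and $\mu$ lies in $[-b,0]$ or between the numbers $\beta-\alpha$ and $\alpha(b^D-b)/(b-1)$. Suppose $\mu$ is one of these two numbers and $2\le i<D$. Then for $u\in\Gamma_i(x)$, the sums of $v$ over $\Gamma_{i-1}(u)$ and over $\Gamma_{i+1}(u)$ satisfy a nontrivial linear relation that does not depend on $u$ or $v$.
\end{lemma}

The last assertion is the case of equality for the Terwilliger polynomial, which is the Gram determinant of these two sums as functions of $u$.

\begin{lemma}\label{cont}
A function in $V_0+\dots+V_j$ that vanishes on a ball of radius $2j$ is zero.
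\end{lemma}
\begin{proof}
We may project onto an irreducible module for the subconstituent algebra at the center of the ball. Let it have endpoint $r$, dual endpoint $t\le j$, and diameter $d$. We have $r+d\le D\le 2t+d$ by \cite[Lemma~7.1]{Cau}, so $r\le2t$. By the split decomposition \cite[Theorem~4.6]{ITT}, a vector in the first $j-t+1$ eigenspaces of the module is zero if it vanishes on the first $j-t+1$ subconstituents of the module. These lie within distance $r+j-t\le2j$ of the center.
\end{proof}

\begin{lemma}\label{FK}
{\rm (See \cite{FK}.)} For each $l$ there are $c,C>0$ with the following property. Suppose $l$ Hermitian contractions have commutators at most $\epsilon$ in the normalized Hilbert--Schmidt norm. Then they are within $C\epsilon^c$, in that norm, of commuting Hermitian contractions.
\end{lemma}

\begin{lemma}\label{BS}
{\rm (See \cite{BS,Ti}.)} Consider a finite point-line geometry whose lines have $q+1\ge3$ points. Suppose each point is collinear with one or all points of each line, and no point is collinear with all points. Suppose some maximal singular subspace has $[m]$ points, $m\ge4$. Then the geometry is a classical polar space of rank $m$ over $\F_q$. It has $[m](q^{m-1}t+1)$ points for some $t\ge1$. If $t=1$ it is $Q^+(2m-1,q)$, and if $t=q$ it is $W(2m-1,q)$ or $Q(2m,q)$.
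\end{lemma}

Dimensions of projective spaces are always vector space dimensions.

\section{The two intersection arrays}

From now on $\Gamma$ is as in Theorem~\ref{A} (the \emph{projective case}) or Theorem~\ref{B} (the \emph{affine case}). Put $k=[n]$ and define
\[
\begin{array}{c|cccc}
&s&\alpha&\psi_i&\gamma\\ \hline
\text{projective}&[n]&q^2+q&[2i+1]&[n-1]\\
\text{affine}&q^{n-1}&q^2-1&q^{2i}&q^{n-2}
\end{array}
\]
With $\rho=s-\psi_1=s-1-\alpha$ we have
\[
c_i=\frac{[2i]\psi_{i-1}}{q+1},\qquad b_i=\frac{(k-[2i])(s-\psi_i)}{q+1},\qquad a_1+1=\rho+\frac{\alpha k}{q+1}.
\]
By \cite[Theorem~8.4.3]{BCN}, $m_1=\kappa-\kappa/q+k$ in the projective case and $m_1=\kappa$ in the affine case.

We write $O(f)$ for a quantity of absolute value at most $q^Cf$, with $C$ an absolute constant. A quantity is \emph{negligible} if it is $O(k^{-c})$ for an absolute $c>0$. For numbers, $\approx$ means that the difference is negligible. \emph{Almost all} means all but a negligible proportion; such statements will come from Markov's inequality. Since $k>q^{n-1}$, we can choose $n_0$ independent of $q$ so that each negligible quantity below is smaller than the fixed powers of $q^{-1}$ with which it is compared.

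Next we describe the known graphs; see \cite[Sections~9.4--9.6]{BCN}. The graph $D_{n,n}(q)$ consists of one family of generators of $Q^+(2n-1,q)$, adjacent when they meet in codimension $2$. Those disjoint from a fixed generator give ${\rm Alt}_n(q)$. Now take the generators of $Q(2n-2,q)$, adjacent when they meet in codimension $1$ or $2$, and the subgraph on those disjoint from a fixed generator. We get $D_{n,n}(q)$ and ${\rm Alt}_n(q)$ again. For $W(2n-3,q)$ the result is the same if $q$ is even; if $q$ is odd we get the Ustimenko graph and ${\rm Qua}_{n-1}(q)$.

The following construction is from \cite{QXGK}. Let $U=\F_q^{n-1}$, and give $U\oplus U^*$ the quadratic form $(u,w)\mapsto w(u)$. Let $c=0$, or let $c=1$ and $q$ be even. A \emph{label} of a generator $G$ is a function $A:G\to\F_q$ such that
\begin{equation}\label{label}
A(\lambda a)=\lambda A(a),\qquad A(a+a')=A(a)+A(a')+c\sqrt{w'(u)}
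\end{equation}
for $a=(u,w)$ and $a'=(u',w')$ in $G$. (The last term is omitted if $c=0$. For $c=1$ the label in \cite{QXGK} is $A^2$.) The bipartite graph $\Lambda^c$ has \emph{core} vertices $G$ and \emph{labelled} vertices $(G,A)$. If $G\cap G'$ has codimension $i$ in $G$, then $G'$ is at distance $i$ from $G$ and $i+1$ from $(G,A)$. The distance from $(G,A)$ to $(G',A')$ is $i$ if the labels agree on $G\cap G'$, and $i+2$ otherwise.

The halved graphs of $\Lambda^0$ and $\Lambda^1$ are $D_{n,n}(q)$ and $\widetilde D_{n,n}(q)$. In the halved graph, the vertices at distance $n$ from a vertex $o$ of $\Lambda^c$ induce ${\rm Alt}_n(q)$ if $c=0$, and $\widetilde{\rm Alt}_n(q)$ if $c=1$ and $o$ is labelled. If $c=1$ and $o$ is the core vertex $U^*$, they induce ${\rm Qua}_{n-1}(q)$, as one sees by reading $A^2$ as a quadratic form on $U$.

\section{The local graphs and the grand cliques}

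In this section we determine the large cliques of $\Gamma$. Scale the inner product on $V_1$ so that $\langle g,h\rangle=m_1\avg_u g(u)h(u)$. Then there are unit vectors $\bar x\in V_1$ with $g(x)=\langle g,\bar x\rangle$. For $\partial(x,y)=i$, the number $u_i=\langle\bar x,\bar y\rangle$ is an affine function of $q^{-2i}$, and $u_i=q^{-2i}+O(1/k)$.

Fix $x$, and put $f_y=\bar y-u_1\bar x$ for $y\in\Gamma(x)$. These vectors are orthogonal to $\bar x$ and sum to $0$. On $\mathbf 1^\perp$ their Gram matrix acts as $(u_1-u_2)(B+q^2I)$.

\begin{lemma}\label{spec}
Each nonprincipal eigenvalue of $B$ equals $\rho$ or lies in $[-q^2,0]$. The multiplicity of $\rho$ is $k+O(1)$.
\end{lemma}
\begin{proof}
The smaller of the two numbers in Lemma~\ref{terw} is $\rho$, and $\rho=\beta-\alpha$ if $n$ is even. So the first assertion needs proof only in the projective case with $n$ odd. Each nonprincipal eigenvalue has $\mu(\mu-\rho)\ge0$, and the traces of $B$ and $B^2$ give $\sum\mu(\mu-\rho)=qkb_1$. The $f_y$ span at most $m_1-1$ dimensions, so $-q^2$ has multiplicity at least $\kappa-m_1=k\rho/(q^2+q)$. This already contributes $qkb_1$, so all other terms vanish. The last assertion follows from ${\rm tr}\,B^2=\kappa(a_1+1)=k\rho^2+O(k^2)$.
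\end{proof}

Call a maximal clique \emph{grand} if it has at least $k^{3/4}$ vertices.

\begin{proposition}\label{grand}
Each grand clique has $s$ vertices. Each vertex lies in $k$ grand cliques, and each edge lies in $q+1$. If $Z\ni x$ is grand and $v$ is the characteristic vector of $Z\setminus x$, then $Bv=\rho v+\alpha\mathbf 1$.
\end{proposition}
\begin{proof}
A vertex outside a maximal clique has at most $c_2$ neighbors in it. Hence two maximal cliques share at most $c_2$ vertices. Take a coclique of maximum size among the common neighbors of an edge. By interlacing it has at most $(q^2+1)^2$ members. Only $O(1)$ common neighbors are adjacent to two members. By maximality, those adjacent to just one given member form a clique. So all but $O(1)$ common neighbors lie in $O(1)$ maximal cliques.

Let $Z\ni x$ be grand, with $v$ as stated, and put $t=|Z|-1$. Then $\|Bv-tv\|^2\le c_2a_1t$. Let $P_0$ project onto the eigenspaces of $B$ for eigenvalues in $[-q^2,0]$. Since $v$ is nearly orthogonal to $\mathbf 1$, Lemma~\ref{spec} gives $t=\rho+O(\sqrt k)$ and then $\|P_0v\|=O(1)$. As $a_1=(q+1)s+O(1)$, each edge lies in exactly $q+1$ grand cliques.

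Put $d_Z=s-|Z|$. Expanding $t^2=v^tBv$ in eigenvectors gives
\[
v^tP_0(\rho I-B)P_0v=\rho\,t\,d_Z/(s-1).
\]
Thus $d_Z/2\le\|P_0v\|^2\le2d_Z$, and $0\le d_Z=O(1)$. If $x$ lies in $k'$ grand cliques, then $\sum_{Z\ni x}d_Z=(k'-k)(s-1)$ by counting edges. So $k'=k+O(1)$.

Let $N$ be the incidence matrix of $\Gamma(x)$ against these cliques. Each row of $NN^t-B$ has $O(1)$ nonzero entries, so $P_0NN^t$ and $P_0N$ have operator norm $O(1)$. Also $\|N\|=O(\sqrt k)$, and $N^tN-sI$ has entries $O(1)$. Therefore
\[
sP_0N=(P_0NN^t)N-P_0N(N^tN-sI)
\]
has Hilbert--Schmidt norm $O(k)$. Hence $\sum d_Z=O(1)$. This sum is a multiple of $s-1$, so it is $0$. Thus $k'=k$, $d_Z=0$ and $P_0v=0$, and the result follows.
\end{proof}

From here on, \emph{clique} means grand clique. Let $C(x,u)$ be the set of cliques $Z\ni x$ with $\partial(u,Z)=\partial(u,x)-1$.

\begin{lemma}\label{cr}
If $\partial(x,u)=i$ then $|C(x,u)|=[2i]$. A clique at distance $i$ from $u$ has $\psi_i$ vertices at distance $i$ from $u$. The function $g_Z(u)=q^{-2\partial(u,Z)-1}$ lies in $V_0+V_1$.
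\end{lemma}
\begin{proof}
We use induction on $i$. The second assertion holds for $i\le1$ by Proposition~\ref{grand}. If it holds for $i-1$, then $|C(x,u)|=(q+1)c_i/\psi_{i-1}=[2i]$. For $2\le i<D$, Lemma~\ref{terw} gives a nontrivial affine relation between $|Z\cap\Gamma_{i-1}(u)|$ and $|Z\cap\Gamma_{i+1}(u)|$, valid for all $Z\ni x$. The first number is not constant. So the second is constant on the cliques outside $C(x,u)$, and equals $(q+1)b_i/(k-[2i])=s-\psi_i$. For $i=D$ we have $[2D]=k$ or $\psi_D=s$. Finally, $q^2\sum_{y\in Z}g_y=q(\rho+q^2)g_Z+\alpha$.
\end{proof}

\section{The Norton algebra}

We now show that Norton multiplication by a vertex is essentially a projection, and we compare these projections.

Let $U_x$ be the image of the $\rho$-eigenspace of $B$ under $v\mapsto\sum v(y)f_y$. Let $p_x$ be the orthogonal projection of $V_1$ onto $U_x$, and put $\sigma=(u_1-u_2)(\rho+q^2)$. The operator $\sum f_yf_y^t-\sigma p_x$ is positive semidefinite of norm $O(1)$.

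The Norton product $g\star h$ is the component of $gh$ in $V_1$. Define
\[
\Theta(f,g,h)=\langle L_fg,h\rangle=\sigma^{-1}(\theta_1-\theta_2)\langle f,g\star h\rangle .
\]
This is a multiple of $\sum_uf(u)g(u)h(u)$, so it is a symmetric tensor. We abbreviate $L_{\bar x}$ to $L_x$.

\begin{lemma}\label{L}
We have $L_x=p_x+(q+1)\bar x\bar x^t+R_x$ with $\|R_x\|=O(1/k)$. Moreover:
\begin{enumerate}
\item[\rm(i)] $\|L_v\|_\HS=O(\sqrt k)\|v\|$ for all $v\in V_1$;
\item[\rm(ii)] $\|L_vp_x\|_\HS=O(1)\|v\|$ if $v$ is orthogonal to $\bar x$ and $U_x$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $gh\in V_0+V_1+V_2$ we have, as in \cite{T2},
\[
\sigma\Theta(\bar x,g,h)=\sum_{y\in\Gamma(x)}g(y)h(y)-\theta_2g(x)h(x)-\frac{\kappa-\theta_2}{m_1}\langle g,h\rangle .
\]
So the formula holds with $\zeta=(\kappa u_1^2-\theta_2)/\sigma=O(1)$ in place of $q+1$. For $y\in\Gamma(x)$, the equation $\Theta(\bar x,\bar y,\bar y)=\Theta(\bar y,\bar y,\bar x)$ gives $\|p_x\bar y\|^2=\zeta(u_1-u_1^2)+O(1/k)$. The left side has average $\sigma\dim U_x/\kappa$. Hence $\zeta=q+1+O(1/k)$.

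For a unit vector $v$ it follows that $\|L_yv\|^2\le(q+1)\langle L_yv,v\rangle+O(1/k)$. Average over $y\in X$, using $\sum_yL_y=0$ and $L_yv=L_v\bar y$. We get $\|L_v\|_\HS^2/m_1=O(1/k)$, which is (i). For (ii), sum over $y\in\Gamma(x)$ instead, using $\sum L_y=\theta_1L_x$ and $\|L_xv\|=O(1/k)$. We get $\sigma\|L_vp_x\|^2_\HS\le\sum\|L_vf_y\|^2=O(k)$.
\end{proof}

For a clique $Z\ni x$ put $f_Z=q\avg_{y\in Z\setminus x}f_y\in U_x$ and $e_Z=(1-q^{-2})^{-1/2}f_Z$. For $\partial(x,u)=i$, Lemma~\ref{cr} gives
\begin{equation}\label{fu}
\langle f_Z,\bar u\rangle=O(1/k)+\begin{cases}q^{1-2i}(1-q^{-2})&\text{if }Z\in C(x,u),\\0&\text{otherwise.}\end{cases}
\end{equation}
Averaging over $u\in Z'$, we see that the Gram matrix of the $e_Z$ differs from $I$ by $O(1/k)$ in each entry.

\begin{lemma}\label{proj}
Let $i=\partial(x,u)$ and $j=\partial(x,w)$ be at most $10$. Then
\[
\Bigl\|p_x\bar u-q^{1-2i}\sum_{Z\in C(x,u)}f_Z\Bigr\|^2=O(1/k),
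\]
\[
\Theta(\bar x,\bar u,\bar w)\approx(q+1)q^{-2i-2j}\bigl(1+(q-1)|C(x,u)\cap C(x,w)|\bigr).
\]
\end{lemma}
\begin{proof}
From $\Theta(\bar x,\bar u,\bar u)=\Theta(\bar u,\bar u,\bar x)$ we get $\|p_x\bar u\|^2=(q^2-1)[2i]q^{-4i}+O(1/k)$. Now expand the square using \eqref{fu}. The second formula follows from the first and Lemma~\ref{L}.
\end{proof}

The symmetry of the last formula in $x,u,w$ is a balanced set condition for cliques. Call two cliques \emph{$i$-close} if each vertex of either is within distance $i$ of the other. This holds as soon as more than $\psi_{i+1}$ vertices of one are within distance $i$ of the other, by Lemma~\ref{cr}. We write \emph{close} for $1$-close.

\begin{lemma}\label{close}
Let $1\le i\le9$.
\begin{enumerate}
\item[\rm(i)] If $\partial(u,Z)=i$, then exactly $[2i+1]$ cliques through $u$ are $i$-close to $Z$.
\item[\rm(ii)] If $\partial(x,u)=i$ and $Z\ni x$, then $C(x,u)\cup\{Z\}\subseteq C(x,u')$ for some $u'\in\Gamma_{i+1}(x)$.
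\end{enumerate}
\end{lemma}
\begin{proof}
(i) Take $w\in Z\cap\Gamma_{i+1}(u)$. For all but $O(1)$ vertices $w'\in Z$, the set $C(u,w)\cap C(u,w')$ consists of the cliques in question, and $C(w,u)\cap C(w,w')=\{Z\}$. Evaluate $\Theta(\bar u,\bar w,\bar w')$ at $u$ and at $w$.

(ii) If $Z\in C(x,u)$, take any neighbor $u'$ of $u$ in $\Gamma_{i+1}(x)$. Otherwise, by (i), some clique through $u$ is $i$-close to $Z$ and is not in $C(u,x)$. Choose $u'$ in it.
\end{proof}

Write $K^{(i)}$ for an operator $K$ acting on factor $i$ of a $3$-tensor. Put $\Theta_x=p_x^{\otimes3}\Theta$, so that $\|\Theta_x\|=O(k)$. For $3$-tensors, $\approx$ means that the norm of the difference, divided by $k$, is negligible.

\begin{proposition}\label{move}
For all $x,u\in X$ and $i,j\in\{1,2,3\}$ we have $p_u^{(i)}\Theta_x\approx p_x^{(j)}\Theta_u$.
\end{proposition}
\begin{proof}
Let $g$ run over an orthonormal basis of $U_u$. Split $(I-p_x)g$ into a multiple of $\bar x$ and a vector as in Lemma~\ref{L}(ii). That lemma gives
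\[
\|(p_x\otimes p_u(I-p_x)\otimes I)\Theta\|^2=\sum_g\|L_{(I-p_x)g}\,p_x\|^2_\HS=O(k).
\]
Hence $(p_x\otimes p_u\otimes p_w)\Theta\approx p_u^{(2)}p_w^{(3)}\Theta_x$ for all $x,u,w$. Apply this to $(p_x\otimes p_u\otimes p_x)\Theta$, once with base $x$ and once with base $u$. We get $p_u^{(2)}\Theta_x\approx p_x^{(1)}p_x^{(3)}\Theta_u$. Likewise $p_x^{(1)}\Theta_u\approx p_u^{(2)}p_u^{(3)}\Theta_x$. Projections do not increase norms, so these four tensors have nearly the same norm. Therefore $p_u^{(3)}$ nearly fixes $p_u^{(2)}\Theta_x$, and $p_x^{(1)}\Theta_u\approx p_u^{(2)}\Theta_x$. Permuting the factors gives the cases $i\ne j$, and these imply the rest.
\end{proof}

\section{A projective space at each vertex}

Throughout this section a vertex $x$ is fixed, and $a,a',z$ denote cliques through $x$. Our goal is to make a projective space out of these cliques.

We work with $k\times k$ matrices indexed by the cliques through $x$. Put $\tau={\rm tr}/k$ and $\|S\|_2^2=\tau(S^tS)$. Write $S\approx S'$ if $\|S-S'\|_2$ is negligible. Let $\Phi v=(\langle e_z,v\rangle)_z$. Both $\Phi\Phi^t-I$ and $\Phi^t\Phi-p_x$ have Hilbert--Schmidt norm $O(1)$, since $\dim U_x=k+O(1)$. Define
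\[
S_u=\Phi p_u\Phi^t\ \ (u\in X),\qquad A_z=\Phi L_{f_z}\Phi^t,\qquad S_z=A_z+q^{-1}I .
\]
These matrices have operator norm $O(1)$. The $A_z$ are the slices of a symmetric tensor $T$, which is a multiple of $\Phi^{\otimes3}\Theta_x$. By Lemma~\ref{L}(i),
\begin{equation}\label{slice}
\Bigl\|\sum_z\xi_zA_z\Bigr\|_2=O(\|\xi\|)\qquad(\xi\in\mathbb R^k).
\end{equation}

\begin{lemma}\label{Su}
We have $S_z\approx q\avg_{y\in z}S_y$. For $1\le i=\partial(x,u)\le10$,
\begin{equation}\label{sum}
\sum_{z\in C(x,u)}S_z\approx[2i-1]I+q^{2i-1}S_u .
\end{equation}
For $y\in\Gamma(x)$ we have $S_y\approx K_y$, where $K_y$ is symmetric and nonnegative, with row sums at most $1$ and $O(1)$ nonzero entries per row. All but $q+1$ of its diagonal entries equal $q^{-2}$. If $y\in z$, then for all but $O(1)$ vertices $w\in z$,
\begin{equation}\label{entry}
K_y(a,a')\ge q^{-3}\qquad(a,a'\in C(x,w)\setminus\{z\}).
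\end{equation}
\end{lemma}
\begin{proof}
By Lemma~\ref{L} we have $\Phi L_u\Phi^t\approx S_u$ and $\Phi L_x\Phi^t\approx I$. This gives the first assertion. By Lemma~\ref{proj}, $\bar u=u_i\bar x+q^{1-2i}\sum_{z\in C(x,u)} f_z+v+v'$, where $v$ is orthogonal to $\bar x$ and $U_x$, and $\|v'\|^2=O(1/k)$. Now \eqref{sum} follows from Lemma~\ref{L}(i),(ii).

Let $P$ be the $0/1$ matrix recording closeness between the cliques through $x$ and those through $y$. Set to zero the rows and columns of the cliques on the edge $xy$. By Lemma~\ref{close}(i), every other row and column has sum $q^2$. Let $\Phi_y$ be the analog of $\Phi$ at $y$. Averaging \eqref{fu} over a clique through $y$ gives $\Phi\Phi_y^t\approx q^{-2}P$. So we may take $K_y=q^{-4}PP^t$. For all but $O(1)$ vertices $w\in z$, the only clique containing $x,y,w$ is $z$. The $q$ other cliques on the edge $yw$ then meet $a$ and $a'$, and \eqref{entry} follows.
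\end{proof}

Define
\[
Y=\frac{q^2}{q-1}\avg_zA_z^2,\qquad\eta=\tau(Y),\qquad\omega(S)=\tau(SY)/\eta .
\]
Write $S\doteq S'$ if $(S-S')Y\approx0$. Since $T$ is symmetric, for any matrix $S$ we have
\begin{equation}\label{Y}
Y(a,a')=\frac{q^2}{q-1}\tau(A_aA_{a'}),\qquad\|S^{(1)}T\|^2=\frac{q-1}{q^2}k^2\tau(SYS^t).
\end{equation}
Call a matrix \emph{tame} if it is $\approx$ a nonnegative matrix with entries $O(1)$ and with $O(1)$ nonzero entries in each row and column.

\begin{lemma}\label{comm}
The matrices $S_u,S_z$ commute with $Y$ up to $\approx$, and with each other up to $\doteq$. We have $S_u^2\doteq S_u$, $Y^2\approx Y$, and $\eta^{-1}=O(1)$. For almost all $a$ we have $A_aY\approx A_a$. The matrices $Y$ and $S_z$ are tame.
\end{lemma}
\begin{proof}
By Proposition~\ref{move}, $S_u^{(i)}T\approx S_u^{(j)}T\approx(S_u^2)^{(j)}T$. By averaging, $S_z^{(i)}T\approx S_z^{(j)}T$. So each of these matrices nearly commutes with almost all slices of $T$, and hence with $Y$. Operators on different factors commute, so $(SS')^{(1)}T\approx(S'S)^{(1)}T$ for any two of them. By \eqref{Y} we get $SS'\doteq S'S$, and similarly $S_u^2\doteq S_u$.

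For $y\in\Gamma(x)$ put $S_y'=S_y-q^{-2}I\approx q^{-1}\sum_{z\ni y}A_z$. Square and average over $y$. Two cliques share $O(1)$ vertices, so the cross terms are negligible by \eqref{slice}. Hence
\[
\avg_y S_y'^2\approx(q^{-2}-q^{-4})Y,\qquad\avg_yS_y'\approx0 .
\]
By \eqref{entry} this gives $\eta^{-1}=O(1)$. Averaging the relation
\[
S_y'^2\doteq(1-2q^{-2})S_y'+(q^{-2}-q^{-4})I
\]
gives $Y^2\approx Y$. Then $\avg_a\|A_a(I-Y)\|_2^2\approx0$. So $A_aY\approx A_a$ for almost all $a$, and $S_y'Y\approx S_y'$ for almost all $y$.

For such a $y$ we have $(q^{-2}-q^{-4})Y\approx S_y'^2-(1-2q^{-2})S_y'$, so $Y$ is close to a sparse matrix. By the first display and Lemma~\ref{Su}, it is also close to a nonnegative matrix. Hence $Y$ is tame. Each $S_z$ is close to a nonnegative matrix, and $\sum_{z\ni y}S_z\approx I+qK_y$. Hence $S_z$ is tame.
\end{proof}

Apply Lemma~\ref{FK} to $Y$ and the matrices $YSY$, for at most ten of the matrices $S=S_u,S_z$. We may then regard these $S$ as random variables on one probability space, with expectation $\omega$. A relation $\doteq$ among them holds up to a negligible error, outside an event of negligible probability. In this sense $S_u\in\{0,1\}$ and $0\le S_z\le q$.

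\begin{lemma}\label{bool}
For every $z$ we have $S_z^2\doteq S_z$. If $\partial(x,u)\le10$ and $z\in C(x,u)$, then $S_uS_z\doteq S_u$. If $a,a'$ are distinct cliques on an edge $xw$, then $S_aS_{a'}\doteq S_w$.
\end{lemma}
\begin{proof}
Let $y\in z\setminus x$. The tensor $T'=S_y^{(2)}T$ has slices $S_yA_a$, and $K_y^{(1)}T'\approx T'$. Therefore
\[
\frac1k\sum_{a,a'}K_y(a,a')\|S_y(A_a-A_{a'})\|_2^2\le\frac2{k^2}\langle T',T'-K_y^{(1)}T'\rangle\approx0 .
\]
Use \eqref{entry} and average over $y$. For almost all $w\in z$, we find that $S_zS_a\approx S_zS_{a'}$ for all $a,a'\in C(x,w)\setminus\{z\}$. By \eqref{sum},
\begin{equation}\label{rel}
S_z(S_z+qS_a-I-qS_w)\approx0 .
\end{equation}

For almost all $z$ we can choose $w,a$ so that \eqref{rel} also holds with $z$ and $a$ exchanged. Where $S_z$ and $S_a$ are both positive, they then equal $(1+qS_w)/(q+1)$. Where only $S_z$ is positive, it equals $1+qS_w$ and is at most $q$. Thus $S_z\le1$. But $\avg_z\omega(S_z-S_z^2)\approx0$, because $\omega(Y)\approx1$. So $S_z\in\{0,1\}$ for almost all $z$.

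For arbitrary $z$, choose $w,a$ in \eqref{rel} with $S_a\in\{0,1\}$. Then $S_z\in\{0,1,1\pm q\}$, and so $S_z\in\{0,1\}$.

By \eqref{sum}, the numbers $\omega(S_u(I-S_z))$ with $z\in C(x,u)$ have negligible sum. So do the numbers $\omega((I-S_w)S_aS_{a'})$ with $a\ne a'$ in $C(x,w)$. Each is a probability, so each is negligible. The last two assertions follow.
\end{proof}

\begin{lemma}\label{dich}
Let $Q$ be a product of at most eight matrices $S_a$, possibly empty. For every $z$, either $\omega(QS_z)\approx\omega(Q)$ or $\omega(QS_z)\approx\omega(Q)/q$. For almost all $a$, at most $q$ cliques $a'$ satisfy $S_{a'}\doteq S_a$.
\end{lemma}
\begin{proof}
By induction on the number of factors, $d=\eta\,\omega(Q)$ satisfies $d^{-1}=O(1)$. By \eqref{slice} we have $\sum_a\omega(QA_a)^2=O(1)$, so $\omega(QA_a)\approx0$ for almost all $a$. From $Q^{(1)}T\approx Q^{(2)}T$ and \eqref{Y} we get, for almost all $a$ and every $a'$,
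\begin{equation}\label{corr}
(QY)(a,a')\approx\frac{q^2\eta}{q-1}\,\omega(QA_aA_{a'}).
\end{equation}
In particular almost all diagonal entries of $QY$ are $\approx d$.

We claim that in almost all rows of $QY$, every entry is $\approx0$ or $\approx d$. The matrix $QY$ is tame, so $QY\approx G\approx G^2$ with $G$ symmetric, nonnegative and sparse. Let $r_a$ be the row sums of $G$. Since $G^2-G$ is sparse, $\avg r_a^2\approx\avg r_a$. Hence $\avg r_a\le1$, up to a negligible error. Almost all rows of $G$ have squared norm $\approx d$ and nearly agree with the same rows of $G^2$. For two such rows, $G(a,a')\le d$ up to a negligible error, by Cauchy--Schwarz. The claim now follows from
\[
\frac1k\sum_{a,a'}G(a,a')\bigl(d-G(a,a')\bigr)\approx d\avg r_a-d .
\]

Given $z$, choose $w\in z$ so that the other $q$ cliques on $xw$ avoid all the exceptional sets above. By \eqref{sum}, $\omega(QS_w)\approx\omega(QS_z)/q$. For two of these cliques, Lemma~\ref{bool} gives $\omega(QA_aA_{a'})\approx\omega(QS_z)/q-\omega(Q)/q^2$. The first assertion follows from \eqref{corr} and the claim.

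For almost all $y$ we have $\omega(S_y)\approx q^{-2}$ and $S_y\approx q^{-2}(I-Y)+S_yY$. The claim applies to $Y$ and $S_yY$. So in almost all rows of $S_y$, the off-diagonal entries are at most $\eta q^{-2}$, up to a negligible error. By \eqref{entry}, $\eta\ge1/q$ up to a negligible error. For almost all $a$, row $a$ of $Y$ has squared norm $\approx\eta$. By \eqref{corr} it has an entry $\approx\eta$ for each $a'$ with $S_{a'}\doteq S_a$. The last assertion follows.
\end{proof}

Call $z$ \emph{null} if $S_z\doteq I$. Divide the other cliques through $x$ into \emph{classes} by the relation $S_a\doteq S_{a'}$.

\begin{theorem}\label{local}
One of the following holds for the vertex $x$.
\begin{itemize}
\item Type I: no clique is null, and each class has one member.
\item Type II: exactly one clique $\nu(x)$ is null, and each class has $q$ members.
\end{itemize}
The classes form a projective space $\mathbb P_x$ over $\F_q$, of dimension $n$ or $n-1$ respectively. Let $\partial(x,u)=i\le4$. Either $C(x,u)$ consists of one clique from each class in a subspace of dimension $2i$, or it consists of $\nu(x)$ and all classes in a subspace of dimension $2i-1$. In both cases $S_u\doteq\prod S_a$, where $a$ runs over a basis of the subspace.
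\end{theorem}
\begin{proof}
Let $W$ be the set of null cliques. For a set $J$ of at most eight cliques put $Q=\prod_{a\in J}S_a$. By Lemma~\ref{dich}, $\omega(Q)\approx q^{-r}$ for an integer $r$, the \emph{rank} of $J$. Put $\bar J=\{z:QS_z\doteq Q\}$. Suppose $J\subseteq C=C(x,u)$ with $i=\partial(x,u)\le10$. Multiply \eqref{sum} by $Q$ and apply $\omega$. This gives $1+(q-1)|\bar J\cap C|\approx q^{r+2i}\omega(S_u)$. Comparing with $J=\emptyset$, we get
\begin{equation}\label{count}
1+(q-1)|\bar J\cap C|=q^r\bigl(1+(q-1)|W\cap C|\bigr).
\end{equation}
By Lemma~\ref{close}(ii) we can make $C$ contain any ten given cliques. If $|W|\ge2$, then by \eqref{count} every class has at least $2q-1$ members, contrary to Lemma~\ref{dich}. So $|W|\le1$.

If $C\supseteq J\cup W$ then $|\bar J\cap C|=[r+|W|]$. This number is unchanged when we enlarge $C$ to include another member of $\bar J$. Hence $|\bar J|=[r+|W|]$. So each class has $q^{|W|}$ members, and $\bar J$ contains $[r]$ classes. Take the sets $\bar J$ of rank $2$ as lines. Then those of rank $3$ are projective planes of order $q$. By the Veblen--Young theorem we have a projective space over $\F_q$, in which $\bar J$ is the span of $J$.

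The description of $C(x,u)$ follows from \eqref{count} with $r=1,2$. Finally, the event $S_u$ is contained in the stated product and has the same probability.
\end{proof}

In particular, $q$ is a prime power.

\section{The points}

Next we extend the hyperplanes of $\mathbb P_x$ to subsets of $X$. After the first proposition, all arguments are exact.

A \emph{hyperplane at $x$} is the set $H$ of cliques in the classes of a hyperplane of $\mathbb P_x$, together with $\nu(x)$ if it exists. Thus $|H|=[n-1]$. Define
\[
v(x,H)=\{u\in X: C(x,u)\subseteq H\}.
\]
These sets will be called \emph{points}, and $\PP$ denotes the set of all points.

\begin{proposition}\label{points}
Let $v$ be a point. Its characteristic function lies in $V_0+V_1$. For each $y\in v$ there is a hyperplane $H_y(v)$ at $y$ with $v=v(y,H_y(v))$. In particular $v$ is convex.
\end{proposition}
\begin{proof}
Let $v=v(x,H)$. By Lemma~\ref{cr}, the function
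\[
\chi=\frac{q^2}{q^2-1}\sum_{Z\in H}(g_Z-q^{-1}g_x)+\frac{qg_x-1}{q-1}
\]
lies in $V_0+V_1$. Its value at $u\in\Gamma_i(x)$ is $q^{1-2i}(|C(x,u)\cap H|-[2i-1])$. By Theorem~\ref{local}, this is $0$ or $1$ for $i\le4$. By Lemma~\ref{cont}, $\chi^2=\chi$ everywhere. So $\chi$ is the characteristic function of $v$.

The set $v$ contains all geodesics from $x$ to its members. So we may assume $y\in\Gamma(x)$. Consider $\Xi=p_y^{(1)}\Theta_x\approx p_x^{(1)}\Theta_y$. Let the operators $p_u$ and $p_Z=q\avg_{u\in Z}p_u$ act on its first factor. By Theorem~\ref{local}, a clique $a\ni x$ lies in the span of $C(x,y)\cup\{a',a''\}$ exactly when $p_ap_{a'}p_{a''}\Xi\approx p_{a'}p_{a''}\Xi$. For $\partial(y,u)\le2$, it lies in the span of $C(x,y)\cup C(x,u)$ exactly when $p_ap_u\Xi\approx p_u\Xi$. The same statements hold at $y$.

Let $a\ni x$ and $Z\ni y$ be close, with neither on the edge $xy$. Then $a\in C(x,u)$ for almost all $u\in Z$. So $p_ap_Z\Xi\approx p_Z\Xi$ by Lemma~\ref{bool}. By symmetry, $p_a\Xi\approx p_Z\Xi$. Hence closeness induces a collineation from $\mathbb P_x/\langle C(x,y)\rangle$ to $\mathbb P_y/\langle C(y,x)\rangle$. For $\partial(y,u)\le2$, it carries the image of $C(x,u)$ to that of $C(y,u)$. Let it carry $H$ to $H'$. Then $v$ and $v(y,H')$ agree within distance $2$ of $y$, so they are equal by Lemma~\ref{cont}.
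\end{proof}

\begin{lemma}\label{gate}
Let $v$ be a point.
\begin{enumerate}
\item[\rm(i)] If $x\in v$ and $Z\ni x$, then $|Z\cap v|=\gamma$ for $Z\in H_x(v)$, and $|Z\cap v|=1$ otherwise.
\item[\rm(ii)] Each $y\notin v$ lies in a unique clique $Z$ with $|Z\cap v|=\gamma$, called the \emph{gate} of $y$ in $v$. We have $\Gamma(y)\cap v=Z\cap v$.
\item[\rm(iii)] For $u\in v$ and $y\notin v$, some geodesic from $u$ to $y$ stays in $v$ until its last step.
\item[\rm(iv)] The ratio $|X|/|v|$ is $q^{n-1}+1$ in the projective case and $q^{n-1}$ in the affine case.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $x\in v$ and $H=H_x(v)$. On $\Gamma(x)$ we have $q\chi=\sum_{Z\in H}1_{Z\setminus x}-\mathbf 1$. So $v$ is regular of valency $\kappa'=[n-1](\gamma-1)/(q+1)$. As $\chi\in V_0+V_1$, each vertex outside $v$ has $\kappa'-\theta_1=\gamma$ neighbors in $v$. Counting edges gives (iv).

By Proposition~\ref{grand}, $B\chi$ takes the value $\gamma-1$ at each $y\in\Gamma(x)\setminus v$. So the neighbors of $y$ in $v$ are mutually adjacent. They lie with $y$ in a unique clique, and this gives (ii).

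A clique $Z\ni x$ outside $H$ meets $v$ only in $x$. Each edge from $x$ to $X\setminus v$ lies in exactly one member of $H$, which must therefore be the gate. So each member of $H$ meets $v$ in at least $\gamma$ vertices. The value of $\kappa'$ forces equality, and this is (i).

For (iii), let $\partial(u,y)=i\ge2$. The number of neighbors of $u$ in $v\cap\Gamma_{i-1}(y)$ is $([2i-1]\psi_{i-1}-c_i)/q$, which is positive.
\end{proof}

For a vertex $x$ and a clique $Z$, define
\[
M_x=\{v\in\PP:x\in v\},\qquad M_Z=\{v\in\PP:|Z\cap v|=\gamma\}.
\]
Then $M_x$ is the dual space of $\mathbb P_x$. Its lines are called \emph{full lines}. For $x\in Z$, the \emph{trace} $M_x\cap M_Z$ is a hyperplane of $M_x$, unless $Z=\nu(x)$, when it is all of $M_x$. Write $v\perp v'$ if some $M_Z$ contains $v$ and $v'$. Any two points of $M_x$ are perpendicular.

\begin{lemma}\label{perp}
If $x\notin v$ and $Z$ is the gate of $x$ in $v$, then $v^\perp\cap M_x=M_Z\cap M_x$. So each point is perpendicular to one or all points of each full line.
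\end{lemma}
\begin{proof}
Let $v'\perp v$. We show that each vertex of $v'$ lies in $v$ or has a gate $Z$ in $v$ with $v'\in M_Z$. This holds for some vertex, by the definition of $\perp$. Suppose it holds for $x$, and let $x'\in v'\setminus v$ be a neighbor with gate $Z'$. If $x\in Z'$, then $Z'$ meets $v'$ twice and we are done.

Otherwise $x$ has a gate $Z\ne Z'$, and $x'\notin Z$. By Lemma~\ref{gate}(iii), each vertex of $Z'\cap v$ is within distance $1$ of $Z$. So $Z$ and $Z'$ are close. Take $u\in Z\cap v'$ at distance $2$ from $x'$. Then $Z'\in C(x',u)\subseteq H_{x'}(v')$. The result follows since $v'$ is connected.
\end{proof}

\section{The cliques and the four cases}

In this section we describe the sets $M_Z$, and we show that the two types of vertex can be arranged in only four ways.

Call $Z$ \emph{heavy at} $x\in Z$ if $x$ has type I or $Z=\nu(x)$. Then $M_x\cap M_Z$ has dimension $n-1$; otherwise it has dimension $n-2$. For an edge $xy$, Theorem~\ref{local} shows that $M_x\cap M_y$ has dimension $n-2$ if some clique on the edge is heavy at $x$, and $n-3$ otherwise. Consequently,
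\begin{equation}\label{heavy}
\text{if a clique on $xy$ is heavy at $x$, then a clique on $xy$ is heavy at $y$.}
\end{equation}
For $\partial(x,y)\ge2$ the dimension is at most $n-4$.

\begin{lemma}
A clique is heavy at all of its vertices, at exactly one, or at none.
\end{lemma}
\begin{proof}
Suppose $Z$ is heavy at $x$ and $x'$ but not at $y$. By \eqref{heavy}, $\nu(y)\ne Z$ contains every vertex at which $Z$ is heavy. So there are $O(1)$ such vertices. There are also only $O(1)$ choices for $y$, since $\nu(y)$ contains $x$ and $x'$. This contradicts $|Z|=s$.
\end{proof}

We call the clique \emph{heavy}, \emph{pointed}, or \emph{light}, respectively. A pointed clique is heavy at its \emph{apex} $x$. In that case $M_y\cap M_Z=M_y\cap M_x$ for all other $y\in Z$, by dimensions. So $M_Z\subseteq M_x$.

\begin{lemma}\label{MZ}
Two points lie on at most one full line. In the projective case, no clique is light, and perpendicular points lie on a full line. In the affine case, if $Z$ is not pointed, then $M_Z$ is partitioned into sets of size $q$, called \emph{affine lines}. The points of an affine line are disjoint and partition $Z$. Points on different affine lines of $Z$ share $\gamma/q$ vertices of $Z$.
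\end{lemma}
\begin{proof}
Let $w\in Z$, and let $v\ne v'$ lie in $M_w\cap M_Z$. For $x\in Z\setminus w$, the subspace $M_x\cap M_w$ has codimension at most $1$ in $M_w\cap M_Z$. So $x$ lies in one or all points of the line $vv'$ of $M_w$. Hence
\[
|Z\cap v\cap v'|=\gamma':=((q+1)\gamma-s)/q>1 .
\]
A point $v''$ on that line contains $v\cap v'$. So at each $y\in v\cap v'$ we have $H_y(v'')\supseteq H_y(v)\cap H_y(v')$. This proves the first assertion.

Suppose $Z$ is not pointed, and let $e$ be the dimension of its traces. Take $v\in M_Z$ and $x\in Z\setminus v$. Then $|M_x\cap M_w|=[e-1]$ for each $w\in Z\cap v$. So exactly $\gamma[e-1]/\gamma'$ points of $M_x\cap M_Z$ meet $v$ within $Z$. In the projective case, this number is $[e]$ for $e=n-1$, and is not an integer for $e=n-2$. This settles that case.

In the affine case the number is $[e]-1$. So the points of $M_Z$ that miss $Z\cap v$ partition $Z\setminus v$. Let $v'$ be one of them and $x\in Z\cap v'$. If $v\cap v'\ne\emptyset$, then by Lemma~\ref{gate}(iii) and convexity, $x$ has a neighbor in $v\cap v'$. That neighbor lies in $Z$, which is impossible.
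\end{proof}

In the affine case, write $v\parallel v'$ if $v,v'$ are perpendicular and disjoint. The \emph{direction} of $v$ is the set of cliques that meet $v$ in exactly one vertex. By Lemma~\ref{gate}(i), the points of $M_x$ have distinct directions.

\begin{lemma}\label{dir}
In the affine case, distinct points $v,v'$ have the same direction if and only if $v\parallel v'$.
\end{lemma}
\begin{proof}
Either condition makes $v,v'$ disjoint. Let $x\in v'$ have gate $Z$ in $v$. If the directions agree, then $v'\in M_Z$, so $v\parallel v'$.

Conversely let $v\parallel v'$, so that $Z\in H_x(v')$. By Lemma~\ref{gate}, exactly $q\gamma=k-[n-1]$ cliques through $x$ meet $v$ once. If one of them were in $H_x(v')$, its vertex in $v$ would lie in two members of $H_x(v')$, and hence in $v'$. So the two directions agree on the cliques that meet $v'$. By symmetry they agree on those that meet $v$, and hence on all.
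\end{proof}

\begin{proposition}\label{cases}
One of the following holds.
\begin{enumerate}
\item[\rm(O)] All vertices have type I.
\item[\rm(S)] All vertices have type II, and every $\nu(x)$ is pointed.
\item[\rm(Q)] We are in the affine case, all vertices have type II, and no clique is pointed.
\item[\rm(T)] The vertices of type I form a point $p$. A clique $Z$ is heavy if and only if $p\in M_Z$, and $p$ is perpendicular to all points.
\end{enumerate}
\end{proposition}
\begin{proof}
First suppose all vertices have type II. By \eqref{heavy}, if $x$ lies in a pointed clique then $\nu(x)$ is pointed. So if (S) fails, some $x$ lies in no pointed clique. Then light cliques exist, and we are in the affine case. Each point outside $M_x$ is parallel to a point of $M_x$. So there are just $[n-1]$ directions, and each occurs in every $M_y$. If $Z$ is pointed and $y\in Z$ is not its apex, take $v\in M_Z\setminus M_y$. Then $v\parallel v'$ for some $v'\in M_y$, and $v'\in M_Z$ by Lemma~\ref{perp}. But $v$ and $v'$ both contain the apex. So (Q) holds.

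Now let $x$ have type I and let $Z\ni x$. For each line of $\mathbb P_x$ through $Z$, count the vertices $y$ for which $C(x,y)$ is that line. These counts have sum $\gamma-1$ in each hyperplane through $Z$, so they are constant. Hence every line of $\mathbb P_x$ is some $C(x,y)$. By \eqref{heavy}, it has $q+1$ heavy members if $y$ has type I, and one otherwise. So the heavy cliques through $x$ form a hyperplane or all of $\mathbb P_x$.

If (O) fails, choose $x$ so that they form a hyperplane $H$, and put $p=v(x,H)$. A neighbor of $x$ has type I exactly when it lies in $p$. Let $y$ be such a neighbor, and let $Z$ be a clique on $xy$. Any other clique $Z'\ni y$ contains some $w\in Z\setminus y$. Then $Z'$ is heavy exactly when $w$ has type I, and $Z'\in H_y(p)$ exactly when $w\in p$. So $H_y(p)$ is the set of heavy cliques through $y$. By connectivity this holds throughout $p$. Each $y\notin p$ has a neighbor in $p$, so it has type II and its gate is $\nu(y)$. Now (T) follows from Lemma~\ref{perp}.
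\end{proof}

\section{The polar space}

In the projective case, $\PP$ already satisfies the one-or-all axiom. In the affine case we must adjoin points at infinity, and the next three lemmas concern that case only.

Call a clique \emph{open} if it is not pointed; in case (T) require also that it is heavy. For an open clique $Z$ put
\[
h(Z)=\{u\in\PP:|Z\cap u|\ne1\}.
\]
Let $\mathcal H$ be the collection of these sets. Whether $u\in h(Z)$ depends only on the direction of $u$. For $x\in Z$ we have $h(Z)\cap M_x=M_Z\cap M_x$.

\begin{lemma}\label{Slight}
In case {\rm(S)}, each class at $x$ contains exactly one light clique $Z$. Its other members are pointed, with apex in $Z$.
\end{lemma}
\begin{proof}
For $w\in\nu(x)\setminus x$, the set $C(x,w)$ consists of $\nu(x)$ and one class, and that class contains $\nu(w)$. By \eqref{heavy}, $w\mapsto\nu(w)$ is a bijection onto the pointed cliques through $x$ other than $\nu(x)$. So there are $s-1=(q-1)[n-1]$ of these.

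Let $Z\ni x$ be light. We have $\sum_{w\in Z}|M_w\cap M_x\cap M_Z|=\gamma[n-2]$, and each term is $[n-3]$ or $[n-2]$. So exactly $q$ terms, including $w=x$, equal $[n-2]$. Hence the class of $Z$ has $q-1$ pointed members, with apex in $Z$. A class with no light member would have $q$ pointed members, and the total count excludes this.
\end{proof}

\begin{lemma}\label{aff}
Let $\ell$ be an affine line of an open clique $Z$. A point outside $h(Z)$ is perpendicular to exactly one point of $\ell$. A point in $h(Z)$ is perpendicular to all or none. The set $h(Z)$ contains one or all points of each full line.
\end{lemma}
\begin{proof}
Let $u\in\PP$ and $K=u^\perp\cap M_Z$. If $u\in M_Z$ then $K=M_Z$. If $Z\cap u=\{x\}$ then $K=M_x\cap M_Z$ by Lemma~\ref{perp}. So let $Z\cap u=\emptyset$.

Suppose $K$ contains no trace $M_x\cap M_Z$. Then it meets each trace in a hyperplane, so $\sum_{v\in K}1_v$ is constant on $Z$. For $v_0\in\ell$, the sum of this function over $Z\cap v_0$ is $\gamma|K\cap\{v_0\}|+\gamma|K\setminus\ell|/q$. Hence $K$ contains all or none of $\ell$.

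Suppose $K\supseteq M_x\cap M_Z$. Then $x$ has type II, $Z$ is light, and the gate of $x$ in $u$ is $\nu(x)$ or is in the class of $Z$. In case (S) the gate has its apex in $Z\cap u$, which is impossible. So we are in case (Q). For each $w\in Z$, the point of $M_w$ with the direction of $u$ lies in $K$. So $K$ has a point $v\notin M_x$. Each full line in $M_Z$ through $v$ meets $M_x$, and hence lies in $K$. So $K$ contains every point of $M_Z$ off the affine line of $v$. Repeating with another $v$ gives $K=M_Z$.

Finally, each of the $q$ sets $v^\perp$ $(v\in\ell)$ contains one or all points of a given full line. A point in two of them is in all. If exactly one of them contains the line, or if they meet it in $q$ distinct points, then $h(Z)$ meets the line once. Otherwise $h(Z)$ contains the line.
\end{proof}

\begin{lemma}\label{inf}
Let $x$ be a vertex, with $x\in p$ in case {\rm(T)}. Each $h\in\mathcal H$ equals $h(Z)$ for an open clique $Z\ni x$, and is determined by $h\cap M_x$. Any two members of $\mathcal H$ other than $\PP$ lie in a \emph{pencil}, that is, a set of $q+1$ members other than $\PP$ such that each point lies in one or all of them.
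\end{lemma}
\begin{proof}
Outside case (S), every gate of $x$ is open, so every direction occurs in $M_x$. Thus $h$ is determined by $h\cap M_x$, which is a hyperplane or $M_x$ by Lemma~\ref{aff}. In cases (O) and (T) we have $h\ne\PP$, since each open clique has a vertex of type I. In case (T) we have $p\in h$. The subspaces that remain are exactly the traces of the open cliques through $x$. Pencils of hyperplanes in $M_x$ give the required pencils.

Consider case (S). We first show that two parallel points $v,v'$ lie on only one affine line. Let $v''$ be a third point on such a line, let $v,v'\in M_{Z'}$, and take $y\in Z'\cap v$. By Lemma~\ref{aff}, $v'^\perp\cap M_y=v''^\perp\cap M_y$. So the gates of $y$ in $v'$ and $v''$ are in one class. Neither is pointed, since each meets two disjoint points in $\gamma$ vertices. By Lemma~\ref{Slight} both are $Z'$, as required.

Now let $Z\ni y$ be light and let $y'$ be adjacent to $y$. Take $v\in M_y\cap M_{y'}\cap M_Z$, and $v'\parallel v$ in $M_Z$. The gate $Z'$ of $y'$ in $v'$ shares an affine line with $Z$, so $h(Z')=h(Z)$ by Lemma~\ref{aff}. By connectivity and Lemma~\ref{Slight}, $\mathcal H$ corresponds bijectively to the hyperplanes of $M_x$.

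Let $h_0,\dots,h_q$ correspond to the hyperplanes through a subspace $K$ of codimension $2$. Fix $v\in K$. Let $\mathcal A$ be the set of points perpendicular to $K$ that have the direction of $v$. It is the union of the affine lines through $v$ in the $q+1$ corresponding light cliques through $x$, so $|\mathcal A|=q^2$. Through each point of $\mathcal A$ there is an affine line belonging to $h_i$, and it lies in $\mathcal A$ by Lemma~\ref{aff}. So $\mathcal A$ is an affine plane with parallel classes $h_0,\dots,h_q$.

Let $u\in\PP$. If $u$ lies in two of the $h_i$, then $u^\perp\cap\mathcal A$ is empty or $\mathcal A$, so $u$ lies in all. If $u\notin h_0$, then $|u^\perp\cap\mathcal A|=q$. The line through two of these points belongs to some $h_i$, and $u\in h_i$.
\end{proof}

Put $\bar\PP=\PP\cup\mathcal H$, where $\mathcal H=\emptyset$ in the projective case. Declare the members of $\mathcal H$ mutually perpendicular, and let $v\perp h$ mean $v\in h$. The \emph{lines} of $\bar\PP$ are the full lines, the pencils, and the sets $\ell\cup\{h(Z)\}$ for $\ell$ an affine line of an open clique $Z$. By Lemmas~\ref{perp}, \ref{dir}, \ref{aff} and \ref{inf}, each element of $\bar\PP$ is perpendicular to one or all elements of each line.

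Any two perpendicular elements lie on a line. Indeed, if one of them is $v\in\PP$, take $x\in v$ as in Lemma~\ref{inf}, and use that lemma or the gate of $x$. There are two exceptions. One involves the element $h(\nu(x))=\PP$ in case (Q), which we denote by $p$. The other involves the points $v\parallel p$ in the affine case (T).

\begin{proposition}\label{OS}
Theorems~\ref{A} and \ref{B} hold in cases {\rm(O)} and {\rm(S)}.
\end{proposition}
\begin{proof}
Each $M_x$ is a maximal singular subspace of $\bar\PP$, of dimension $m=n$ or $m=n-1$ respectively. No point lies in every $M_x$, so Lemma~\ref{BS} applies. We have $|\PP|=[m]|X|/|v|$, and $|\mathcal H|=[m]$ in the affine case. So $|\bar\PP|=[m](q^{n-1}+1)$. Thus $\bar\PP$ is $Q^+(2n-1,q)$ in case (O), and $W(2n-3,q)$ or $Q(2n-2,q)$ in case (S). In the affine case, $\mathcal H$ is a generator disjoint from every $M_x$.

The map $x\mapsto M_x$ is an injective homomorphism from $\Gamma$ to the corresponding graph of Section 3. The two graphs have the same order and valency, so it is an isomorphism.
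\end{proof}

\section{The degenerate cases}

It remains to treat cases (Q) and (T), in which $p$ is perpendicular to all of $\bar\PP$. Delete $p$, and identify elements that have the same perpendicular set. Call the quotient $\Pi$ and the quotient map $\pi$. The lines of $\Pi$ are the images of the lines that miss $p$.

\begin{lemma}\label{base}
We have $\Pi\cong Q^+(2n-3,q)$. The fibers of $\pi$ are the lines through $p$ with $p$ removed, except that in case {\rm(Q)} each member of $\mathcal H\setminus\{p\}$ is a fiber by itself.
\end{lemma}
\begin{proof}
We check that $\pi$ is injective on each line missing $p$. This is clear for pencils. Two points of a full line in $M_x$ are separated by a trace $M_x\cap M_Z$, which we choose through $p$ if $p\in M_x$. A point of $M_Z\setminus M_x$ is then perpendicular to just one of them. For a line $\ell\cup\{h(Z)\}$ and $v\in\ell$, choose $x\in Z\cap v$ with $Z$ not null at $x$. A point of $M_x\setminus M_Z$ is perpendicular to $v$ and to no other element of the line.

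A line through $p$ maps to one element. So a point $v\parallel p$ has the same image as a member of $\mathcal H$, and perpendicular elements of $\Pi$ are collinear. For $x$ as in Lemma~\ref{inf}, the image of $M_x$ is a maximal singular subspace of dimension $n-1$. By Lemma~\ref{BS}, $|\Pi|\ge[n-1](q^{n-2}+1)$.

In case (Q), we have $|\PP|=q^{n-1}[n-1]$ and $|\mathcal H\setminus\{p\}|=[n-1]$. In case (T), sorting by gates at $x\in p$ and using $|M_Z|=s[n-1]/\gamma$ for heavy $Z$ gives $|\bar\PP|=[n]+q^{n-1}[n-1]$. The stated sets are contained in fibers, so the reverse inequality holds. The result follows.
\end{proof}

Identify $\Pi$ with the quadric of $U\oplus U^*$ from Section 3. In the affine case, arrange that the generator $\pi(\mathcal H)$ is $U^*$. Let $\mathcal G$ be the set of all generators in the projective case, and the set of those disjoint from $U^*$ in the affine case. Subspaces of members of $\mathcal G$ are called \emph{admissible}.

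\begin{lemma}\label{big}
For $G\in\mathcal G$, the set $\pi^{-1}(G)\cup\{p\}$ with its lines is a projective space of dimension $n$.
\end{lemma}
\begin{proof}
This is clear if $G=\pi(M_x)$ with $x$ of type I. Next let $G=\pi(M_Z)$ with $Z$ heavy, in case (Q) or the projective case (T). Then $Z$ has $q^{n-1}$ vertices $y$ of type II, and each $M_y$ maps isomorphically onto $G$. Two of the $M_y$ meet in a hyperplane, so together they realize all $q^{n-1}$ lifts of any basis of $G$. Hence two or three points with independent images span a line or a projective plane in some $M_y$. The preimage of a line of $G$, together with $p$, is a subspace with $q^2+q+1$ points, so it too is a projective plane. Now apply the Veblen--Young theorem.

Every $G\in\mathcal G$ arises in one of these ways. In the affine case, the vertices of $p$ in case (T), or the heavy cliques in case (Q), give $q^{1-n}|X|=|\mathcal G|$ distinct members. In the projective case, each vertex of $p$ lies in $[n-1]$ heavy cliques, and each heavy clique has $[n-1]$ vertices in $p$. So the generators obtained are closed under adjacency in the dual polar graph.
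\end{proof}

\begin{proposition}\label{coord}
There is a value of $c$ as in Section 3 with the following property. The points over admissible vectors $a\ne0$ can be given homogeneous coordinates $(a,\xi)$, $\xi\in\F_q$, so that the full lines over admissible $2$-spaces are the graphs of the functions satisfying \eqref{label}.
\end{proposition}
\begin{proof}
For $G\in\mathcal G$, write the space of Lemma~\ref{big} as $\mathbb P(\tilde G)$, with $\pi$ induced by a linear map $\tilde G\to G$. Choose a vector $p_G$ spanning its kernel. If $\dim(G\cap G')\ge2$, the identity on the common points is induced by a unique linear map that covers the identity of $G\cap G'$.

Give $\mathcal G$ its usual structure as a dual polar graph or an alternating forms graph. The members containing a given admissible subspace form a connected graph of the same kind. In such a graph, all cycles are generated by those of length at most $4$. For the dual polar graph, this is because two neighbors of a vertex that are closer to a base vertex have a common neighbor closer still. For the alternating forms graph, it is because the exterior square is presented by commutativity and bilinearity relations on decomposable elements.

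The generators on a short cycle share a subspace of dimension at least $2$, and over it the composite of our linear maps is the identity. So we can rescale the $p_G$ to correspond under these maps. We can also identify the fibers over an admissible $a\ne0$ in all the $\tilde G$ to one set $F_a$. The group $\F_q$ acts regularly on $F_a$ by translation. Scalar multiples are well defined, and so are sums within an admissible subspace.

Choose a linear lifting of $U$ to $\tilde U$. Let $(u,w)$ and $(u',0)$ span an admissible $2$-space. Adding the lift of $(u',0)$ gives a bijection $F_{(u,w)}\to F_{(u+u',w)}$. These bijections commute around each triangle that spans an admissible $3$-space. For fixed $w$ they form a graph of diameter at most $2$, so its cycles are generated by those of length at most $5$. Each of these is filled by such triangles, using a vertex $(u'',w)$ with $u''$ outside the span of the others. So the sets $F_{(u,w)}$ are identified with one set $F_w$.

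Let $(u,w),(u',w')$ span an admissible $2$-space, and put $t=w'(u)=-w(u')$. The resulting sum $F_w\times F_{w'}\to F_{w+w'}$ depends only on $w,w',t$. Indeed, two choices of $(u,u')$ differ by vectors in $\ker w\cap\ker w'$, and each can be compared with a third choice in general position inside an admissible $4$-space. The sums with $t=0$ make $\bigcup_wF_w$ a vector space. To check an axiom, choose the $u$'s independent in the common kernel of the $w$'s involved. Split this extension of $U^*$ by $\F_q$. Then each $F_w$ becomes $\F_q$, and in general
\[
(a,\xi)+(a',\xi')=\bigl(a+a',\ \xi+\xi'+\varphi(w,w',t)\bigr),\qquad\varphi(w,w',0)=0 .
\]

If $t\ne0$ then $w,w'$ are independent. Take independent $w_1,w_2,w_3$ and independent $u_1,u_2,u_3$, with $w_2(u_1)=-w_1(u_2)=t$ and all other $w_i(u_j)=0$. Associativity gives $\varphi(w_1,w_2,t)=\varphi(w_1,w_2+w_3,t)$. Commutativity gives $\varphi(w,w',t)=\varphi(w',w,-t)$. Hence $\varphi$ depends only on $t$. Scalar multiplication gives $\varphi(\lambda^2t)=\lambda\varphi(t)$. For odd $q$, take $\lambda=-1$ to get $\varphi=0$. For even $q$ we get $\varphi(t)=\varphi(1)\sqrt t$, and we rescale $\xi$ so that $\varphi(1)\in\{0,1\}$.
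\end{proof}

\begin{proof}[Proof of Theorems~\ref{A} and \ref{B}]
By Propositions~\ref{cases} and \ref{OS} we may assume (Q) or (T). We define a map from $X$ to $\Lambda^c$. Send a vertex $x$ of type I to the core vertex $\pi(M_x)$. For $y$ of type II, $M_y$ maps isomorphically onto a generator $G$. In case (Q) and the projective case (T) we have $G\in\mathcal G$. By Proposition~\ref{coord}, $M_y$ is the graph of a label $A_y$, and we send $y$ to $(G,A_y)$.

In the affine case (T), $G\cap U^*$ is spanned by a vector $a$ representing $\pi(h(\nu(y)))$. Proposition~\ref{coord} defines $A_y$ on $G\setminus U^*$, and \eqref{label} holds for pairs that are independent modulo $a$. Subtracting a label of $G$, we get a function $A$ that is additive on such pairs. Then $A(a'+a)-A(a')$ does not depend on $a'$, so $A_y$ extends uniquely to a label. Let $v\in M_y$ lie over $a$. The value $A_y(a)$ is determined by any line of $M_y$ through $v$, so it is constant as $y$ runs over the connected set $v$. Take this value as the coordinate of $v$. Again $M_y$ is the graph of $A_y$, and we send $y$ to $(G,A_y)$.

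The map is injective. Vertices of one type give generators in one family, and the two types give different families. For an edge $xy$, the dimension of $M_x\cap M_y$ is at least $n-3$, and it is $n-2$ if $x$ has type I. By the distance formula in Section 3, the images of $x$ and $y$ are at distance $2$. In the projective case, comparing orders and valencies shows that $\Gamma$ is a halved graph of $\Lambda^c$. This proves Theorem~\ref{A}.

For Theorem~\ref{B}, it suffices to find a vertex $o$ of $\Lambda^c$ at distance $n$ from the whole image of $X$. In case (Q), take the core vertex $U^*$.

In case (T), exactly $q-1$ points of $\PP$ lie over each nonzero $a\in U^*$. So some value $A_0(a)$ is not the coordinate of any of them. Each generator $G$ with $G\cap U^*=\langle a\rangle$ comes from a heavy clique, which has $q^{n-1}-q^{n-2}$ vertices of type II. These must give all the labels $A$ of $G$ with $A(a)\ne A_0(a)$. In particular $A_0(a)$ is unique, $A_0$ is homogeneous, and the points over $a$ have distinct coordinates.

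We claim that $A_0$ is linear. Let $A'$ be a linear function on a $2$-space $L\subseteq U^*$. Extend it to a label of a generator $G'$ with $G'\cap U^*=L$. Let $A'$ agree with $A_0$ on $j$ of the $q+1$ projective points of $L$. Then $(G',A')$ has $q^{n-2}(q+1-j)$ neighbors in the image of $X$. Their spaces $M_y$ meet pairwise in dimension at least $n-3$, so they are mutually adjacent in $\Gamma$. There are therefore at most $s=q^{n-1}$ of them, and $j\ge1$.

Over the $q^2$ choices of $A'$, both $j$ and $j(j-1)$ have average $(q+1)/q$. So $(j-1)(q+1-j)$ has average $0$. Hence $j\in\{1,q+1\}$, and $j=q+1$ occurs. Thus $A_0$ is linear on every $L$, and the claim follows. So $A_0$ is a label of $U^*$, and $o=(U^*,A_0)$ is the required vertex.
\end{proof}

\section{Directions for future research}

We close with two problems.

\begin{problem}\rm
Remove the eigenvalue hypothesis for odd $n$ in Theorem~\ref{B}. It is used only in Lemma~\ref{spec}. By Lemma~\ref{terw}, one must exclude nonprincipal eigenvalues $\mu$ of $B$ with $q^{n-1}-q^2<\mu\le q^n-q^2$.
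\end{problem}

\begin{problem}\rm
Find the least $n_0$ for which Theorems~\ref{A} and \ref{B} hold.
\end{problem}

\end{document}
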